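\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[Maxwell equations and Hodge Laplacian on ellipsoids]{Separation of variables for Maxwell equations and Hodge Laplacian on ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Hodge Laplacian of any Levi-Civita metric, in particular of an ellipsoid with distinct axes in any dimension, is integrable on forms of every degree. On a compact manifold all its eigenforms with non-zero eigenvalue are obtained by separation of variables.

As an application we reduce to ordinary differential equations two classical problems for a perfectly conducting triaxial ellipsoid: the determination of all its electromagnetic resonances, and the scattering at arbitrary frequency. The scattering matrix turns out to be diagonal in an eigenbasis of the Dirac monopole in a harmonic field.
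\end{abstract}

\tableofcontents

\section{Introduction}

The exact theory of electromagnetic waves near a bounded body begins with Mie \cite{Mie} and Debye \cite{Debye}, who treated the sphere by separation of variables. The natural next case is the triaxial ellipsoid. For scalar waves it leads to the ellipsoidal wave equation, see \cite{Arscott}. For Maxwell equations, however, the ellipsoidal coordinates are missing from the classical list of separable systems \cite[Ch.~13]{MF}. The analytic results for the triaxial case known to us are approximate, mostly low-frequency expansions \cite{Dassios,Stevenson}.

There is a geometric version of the problem. Matveev and Topalov \cite{MT} proved that the Laplace--Beltrami operator on functions is quantum integrable for the Levi-Civita metrics, a class which includes the ellipsoids (for general St\"ackel systems see \cite{KM}). Does the same hold on differential forms? This is not automatic: the Dirac operator of a Liouville surface has a non-trivial second order symmetry only for special metrics \cite{FMRS}.

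Our starting point is the work of Veselov and Ye \cite{VY} on integrable Schr\"odinger operators on a surface with magnetic field $B$ and potential $h$. They noticed that the last quantum integrability condition is obtained from a classical one by interchanging $h$ and $B$, and linked the self-dual case $h=\pm B$ with the factorisation of the Hamiltonian \cite{FV}. So for a factorised operator the quantum condition costs nothing. An example is Ferapontov's integrable operator \cite{Fer}, defined for any St\"ackel surface, in which both $h$ and $B$ equal the Gaussian curvature. This is the Hodge Laplacian on 1-forms. Veselov and Ye also showed how formulas which are singular where two St\"ackel coordinates collide become regular on the quotient of a torus by an involution.

We carry both ideas to all dimensions. The curvature now plays the role of a non-abelian magnetic field, and the factorisation is $\Delta=d\delta+\delta d$. We include $d$ and $\delta$ in polynomial pencils of first order operators, whose products commute and have a complete set of separated eigenforms.

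For Maxwell equations the result is as follows. Consider the ellipsoid $\sum y_k^2/\alpha_k\le 1$ in $\mathbb R^3$ with $\alpha_1>\alpha_2>\alpha_3>0$, and put
$$
L=\diag(\alpha_1,\alpha_2,\alpha_3)-y\otimes y,\qquad f(x)=-4(x-\alpha_1)(x-\alpha_2)(x-\alpha_3).
$$
The eigenvalues $x_1\ge x_2\ge x_3$ of $L$ are the ellipsoidal coordinates. If $\phi_1,\phi_2,\phi_3$ solve the equation
\begin{equation}\label{ode3}
f\phi''+\Big(\frac{f'}2-\frac{f}{x-\nu}\Big)\phi'+\kappa^2(x-\nu)(x-\nu')\phi=0
\end{equation}
with constants $\nu,\nu'$, then the field
\begin{equation}\label{field}
\mathbf E=(L-\nu)^{-1}\nabla\big(\phi_1(x_1)\phi_2(x_2)\phi_3(x_3)\big)
\end{equation}
satisfies $\curl\curl\mathbf E=\kappa^2\mathbf E$, $\dv\mathbf E=0$. It obeys the perfect conductor condition if $\phi_3(0)=0$. We prove that {\it the fields of this form give a complete orthogonal system of the modes of the cavity}, and that they diagonalise the scattering matrix of the ellipsoid.

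The closest earlier work comes from general relativity. Lunin \cite{Lunin1} and Frolov, Krtou\v s, Kubiz\v n\'ak and Santos \cite{KFK,FKKS} separated the Maxwell and Proca equations on rotating black hole backgrounds by applying the resolvent of a Killing--Yano tensor to a gradient. Formula (\ref{field}) is an analogue of their ansatz. Higher forms were considered in \cite{Lunin2} and symmetry operators in \cite{HTY}. Those metrics have many Killing fields, while ours may have none. To our knowledge, neither the separation in the triaxial case nor the completeness theorem below was known.

In the next two sections we state and prove the general result. Sections 4 and 5 deal with the spectrum of ellipsoids and with scattering.

\section{Hodge Laplacian of Levi-Civita metrics: separation of variables}

Let $(M,g)$ be an oriented Riemannian manifold of dimension $n\ge2$ and let $L$ be a smooth field of self-adjoint endomorphisms of $TM$. A {\it Levi-Civita chart} is a coordinate box in which
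\begin{equation}\label{LC}
g=\sum_{i=1}^n\prod_{k\ne i}|x_i-x_k|\,du_i^2,\qquad L=\diag(x_1,\dots,x_n),
\end{equation}
where $x_i=x_i(u_i)$ and $x_1>\dots>x_n$. We call $(M,g,L)$ a {\it Levi-Civita manifold} if such charts cover a dense subset of $M$. If $M$ has a boundary, we also require that a dense subset of $\partial M$ is covered by such charts, in each of which $\partial M$ is a level set of a coordinate.

The main source of examples is geodesic equivalence. A connected manifold with two metrics having the same unparametrised geodesics is of this kind, provided that their relative eigenvalues are distinct at some point \cite{LeviCivita,MT}.

For $I\subset\{1,\dots,n\}$ denote by $I^c$ the complement and write $Ii$ for $I\cup\{i\}$. Put $\partial_i=\partial/\partial u_i$ and
$$
V_I=\prod_{i<j,\ i,j\in I}(x_i-x_j)>0,\qquad \pi^I_i=\prod_{k\in I\setminus i}(x_i-x_k),\qquad \varepsilon_i=(-1)^{i-1}.
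$$
Note that $\varepsilon_i$ is the sign of $\prod_{k\ne i}(x_i-x_k)$. We write differential forms as
$$
A=\sum_I V_I\,a_I\,du_I
$$
and call $a_I$ the components of $A$. From (\ref{LC}) the pointwise norm and the $L^2$ product are
\begin{equation}\label{norm}
|A|^2=\sum_I\frac{|a_I|^2}{\prod_{i\in I,\,k\notin I}|x_i-x_k|},\qquad
\langle A,A'\rangle=\int\sum_I V_IV_{I^c}\,a_Ia'_I\,du .
\end{equation}
We have $V_J/V_{J\setminus j}=(-1)^{\#\{k\in J:\,k<j\}}\pi^J_j$, and $V_{J\setminus j}$, $V_{J^c}$ do not depend on $u_j$ for $j\in J$. Therefore $d$ and its formal adjoint $\delta$ act on the components by
\begin{equation}\label{ddelta}
(da)_J=\sum_{j\in J}\frac{\partial_ja_{J\setminus j}}{\pi^J_j},\qquad
(\delta a)_I=\sum_{j\notin I}\frac{-\varepsilon_j\partial_ja_{Ij}}{\pi^{I^c}_j}.
\end{equation}

These sums are divided differences, which suggests completing them to interpolation polynomials. Let $\Lambda_z$ be the natural action of $z-L$ on forms, and let $\bar\Lambda_w=*^{-1}\Lambda_w*$. They multiply $a_I$ by $\prod_{k\in I}(z-x_k)$ and $\prod_{k\notin I}(w-x_k)$ respectively. Define
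$$
d_z=d\circ\Lambda_z,\qquad \delta_w=\delta\circ\bar\Lambda_w,\qquad T(z,w)=\delta_w\,d_z .
$$
These differential operators are smooth on the whole of $M$. By (\ref{ddelta}) and the Lagrange formula:
\begin{itemize}
\item $(d_za)_J$ is the polynomial in $z$ of degree less than $|J|$ which equals $\partial_ja_{J\setminus j}$ at $z=x_j$, $j\in J$;
\item $(\delta_wa)_I$ is the polynomial in $w$ of degree less than $|I^c|$ which equals $-\varepsilon_j\partial_ja_{Ij}$ at $w=x_j$, $j\notin I$.
\end{itemize}
Fix $0\le p\le n-1$. On $p$-forms $T(z,w)$ has bidegree $(p,n-p-1)$, and its top coefficient is $\delta d$.

Take two complex polynomials
\begin{equation}\label{RS}
R(z)=z^p+\cdots,\qquad S(w)=\lambda w^{n-p-1}+\cdots,
\end{equation}
and for each $i$ a solution of the system
\begin{equation}\label{sys}
\frac{d\phi_i}{du_i}=R(x_i)\chi_i,\qquad -\varepsilon_i\frac{d\chi_i}{du_i}=S(x_i)\phi_i .
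\end{equation}
For $0\le m\le n$ let $A_m$ be the $m$-form with the components
\begin{equation}\label{prod}
a_I=\prod_{i\in I}\chi_i\prod_{i\notin I}\phi_i .
\end{equation}
We call $A_p$ a {\it separated form}. For all $I$ and $i\notin I$ we have
\begin{equation}\label{full}
\partial_ia_I=R(x_i)a_{Ii},\qquad -\varepsilon_i\partial_ia_{Ii}=S(x_i)a_I .
\end{equation}
Since interpolation reproduces polynomials of low degree, it follows that
\begin{equation}\label{ladder}
d_zA_m=R(z)A_{m+1}\ \ (m\ge p),\qquad \delta_wA_m=S(w)A_{m-1}\ \ (m\le p+1).
\end{equation}
Comparing the top coefficients, we get
\begin{equation}\label{max}
\delta A_p=0,\quad dA_p=A_{p+1},\quad \delta A_{p+1}=\lambda A_p,\quad dA_{p+1}=0.
\end{equation}
Thus $A_p$ is a co-closed eigenform of $\Delta$, and $T(z,w)A_p=R(z)S(w)A_p$.

Our main result is the converse. For compact $M$ let $\mathcal H^p_\lambda$ be the space of smooth $p$-forms with
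$$
\delta A=0,\qquad \delta dA=\lambda A,\qquad \iota^*A=0,
$$
where $\iota$ is the inclusion of the (possibly empty) boundary.

\begin{Theorem}\label{main}
Let $(M,g,L)$ be a Levi-Civita manifold and $0\le p\le n-1$.

{\rm (i)} The operators $T(z,w)$ preserve the space of co-closed $p$-forms and commute on it.

{\rm (ii)} Let $A$ be a co-closed joint eigenform of all $T(z,w)$ with $\delta dA=\lambda A$, $\lambda\ne0$. Then its eigenvalue is $R(z)S(w)$ with $R,S$ as in {\rm(\ref{RS})}. In every Levi-Civita chart $A$ is a linear combination of separated forms with these $R,S$.

{\rm (iii)} If $M$ is compact and $\lambda>0$, then for real $z,w$ the operators $T(z,w)$ preserve $\mathcal H^p_\lambda$ and are symmetric. Hence $\mathcal H^p_\lambda$ has an orthogonal basis of joint eigenforms with real $R,S$.
\end{Theorem}

By Hodge theory \cite{Schwarz} the spaces $\mathcal H^p_\lambda$ are finite-dimensional. The $\lambda$-eigenspace of $\Delta$ on $p$-forms with relative boundary conditions is $\mathcal H^p_\lambda\oplus d\mathcal H^{p-1}_\lambda$ for $\lambda>0$, and the absolute conditions are obtained by applying $*$. So the theorem covers all eigenforms except the harmonic ones. For $p=0$ the $T(z,w)$ are the operators of \cite{MT}.

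\section{Proof of the completeness}

The use of commuting symmetric operators to prove completeness is standard in multiparameter spectral theory \cite{Volkmer}. To avoid computing commutators, we show that operator identities can be tested on the separated forms.

\begin{Lemma}\label{test}
Let $\mathcal P$ be a linear differential operator on $p$-forms in a Levi-Civita chart. If $\mathcal P$ annihilates all separated forms, then it annihilates all co-closed $p$-forms.
\end{Lemma}

\begin{proof}
Let $\sigma(\xi)$ be the principal symbol of $\mathcal P$ at a given point. For a complex covector $\xi$ at this point define the polynomial $P$ of degree at most $n-1$ by $P(x_i)=-\varepsilon_i\xi_i^2$. For generic $\xi$ all $\xi_i$ are non-zero and $P$ has $n-1$ distinct roots. Choose $p$ of them, $\nu_1,\dots,\nu_p$, and write $P=RS$ with $R=\prod(z-\nu_a)$.

Consider (\ref{sys}) for the pair $(R,\tau^2S)$. In terms of $\phi_i$ and $\tilde\chi_i=\chi_i/\tau$ it reads
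$$
\phi_i'=\tau R(x_i)\tilde\chi_i,\qquad \tilde\chi_i'=-\tau\varepsilon_iS(x_i)\phi_i .
$$
At our point take the initial data $(\phi_i,\tilde\chi_i)=(1,\xi_i/R(x_i))$. This is an eigenvector of the right-hand side with the eigenvalue $\tau\xi_i$. So the $m$-th derivative of the solution at this point is $(\tau\xi_i)^m$ times the initial data, up to $O(\tau^{m-1})$. Letting $\tau\to\infty$ in $\mathcal PA_p=0$, we find that $\sigma(\xi)$ annihilates
$$
\sum_{|I|=p}V_I\prod_{i\in I}\frac{\xi_i}{R(x_i)}\,du_I .
$$
By the Cauchy determinant formula this form is a non-zero multiple of $\eta_{\nu_1}\wedge\dots\wedge\eta_{\nu_p}$, where
$$
\eta_\nu=\sum_i\frac{\xi_i\,du_i}{x_i-\nu}.
$$

The $n-1$ covectors $\eta_\nu$ with $P(\nu)=0$ are linearly independent, because a non-zero sum $\sum c_\nu/(x-\nu)$ cannot have $n$ zeros. They are orthogonal to $\xi$: the product $g(\xi,\eta_\nu)$ is, up to sign, the divided difference of order $n-1$ of the polynomial $P(x)/(x-\nu)$, which has degree $n-2$. Hence their wedge products span $\Lambda^p\xi^\perp$, and $\sigma(\xi)\circ\iota_\xi=0$ on $(p+1)$-forms. This holds for generic $\xi$ and therefore for all $\xi$.

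Since $p<n$, the exactness of the Koszul complex gives $\sigma(\xi)=q(\xi)\circ\iota_\xi$ with polynomial $q$ (in particular $\sigma=0$ if $p=0$ or if $\mathcal P$ has order zero). In an orthonormal frame this is a linear problem with constant coefficients, so $q$ can be chosen smooth in the point. Subtracting from $\mathcal P$ a suitable operator $\mathcal Q\circ\delta$, we lower its order without changing its action on co-closed forms. The separated forms are co-closed, so we can proceed by induction.
\end{proof}

{\it Proof of} (i). The operator $T(z,w)$ has the left factor $\delta$, so its image is co-closed. The commutator $[T(z,w),T(z',w')]$ annihilates all separated forms. By Lemma \ref{test} it annihilates the co-closed forms in every chart, and by continuity on the whole of $M$.

\medskip
{\it Proof of} (ii). Let $t=(t_{ab})$ stand for the coefficients of a polynomial $t(z,w)$ of bidegree $(p,n-p-1)$. Suppose that a differential operator $\mathcal P(t)$ depends polynomially on $t$ and annihilates each separated form when $t$ is its eigenvalue $R(z)S(w)$. Substitute for $t_{ab}$ the coefficients of $T(z,w)$, placed to the right of all other operators. The result annihilates all separated forms, and hence all co-closed forms. Consequently $\mathcal P(t)A=0$ for our eigenform $A$ and its eigenvalue $t$.

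Apply this first to the multiplication by $t(z,w)t(z',w')-t(z,w')t(z',w)$. We see that this expression vanishes for the eigenvalue of $A$. Since its top coefficient is $\lambda\neq0$, we get $t=R(z)S(w)$.

Next let $d_*$ be the coefficient of $z^p$ in $d_z$, and $\delta_*$ the coefficient of $w^{n-p-1}$ in $\delta_w$, on forms of any degree. Put
\begin{equation}\label{Am}
A_{p+k}=d_*^{\,k}A,\qquad A_{p-k}=\lambda^{-k}\delta_*^{\,k}A,\qquad k\ge0.
\end{equation}
For a separated form this agrees with (\ref{prod}), by (\ref{ladder}). The quantities $\lambda$, $\lambda R$ and $S$ are linear in $t$. So, after multiplication by a high power of $\lambda$, each equation (\ref{full}) for the components of the forms (\ref{Am}) takes the shape $\mathcal P(t)A=0$. These equations hold for separated forms, and therefore they hold for $A$.

Finally, regard $(a_I)$ as a function with values in $(\mathbb C^2)^{\otimes n}$. Then (\ref{full}) says that it satisfies the $i$-th system (\ref{sys}) in the $i$-th factor. Thus
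\begin{equation}\label{tensor}
(a_I)\in W_1\otimes\dots\otimes W_n,
\end{equation}
where $W_i$ is the two-dimensional solution space of the $i$-th system. This proves (ii).

\medskip
For (iii) we need two more lemmas, in which $M$ is compact.

\begin{Lemma}\label{green}
For any smooth real $p$-forms with $\iota^*A=\iota^*A'=0$ we have
$$
\langle\bar\Lambda_wd_zA,dA'\rangle-\langle\bar\Lambda_wd_zA',dA\rangle=
\langle\Lambda_z\delta_wA,\delta A'\rangle-\langle\Lambda_z\delta_wA',\delta A\rangle .
$$
\end{Lemma}

\begin{proof}
Assume first that $A$ is supported in a Levi-Civita chart. Expand both sides using (\ref{norm}) and (\ref{ddelta}). The terms with two derivatives in the same direction cancel on each side. The remaining terms are labelled by a set $K$ with $|K|=p-1$ and an ordered pair $i\ne j$ outside $K$. Put $J=Kij$ and
$$
\Pi=\prod_{k\in K}(z-x_k)\prod_{k\in J^c}(w-x_k).
$$
The left and the right sides are the integrals of the sums of
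$$
c\,\Pi\,\partial_ja_{Ki}\,\partial_ia'_{Kj}\qquad\text{and}\qquad c'\,\Pi\,\partial_ia_{Ki}\,\partial_ja'_{Kj}
$$
respectively, where
$$
c=\frac{V_JV_{J^c}(x_j-x_i)}{\pi^J_i\pi^J_j},\qquad
c'=\varepsilon_i\varepsilon_j\frac{V_KV_{K^c}(x_i-x_j)}{\pi^{K^c}_i\pi^{K^c}_j}.
$$
Both $c$ and $c'$ have modulus $V_KV_{J^c}$. They have the same sign, since $\pi^J_i\pi^{K^c}_i$ has the sign of $\varepsilon_i(x_i-x_j)$. So $c=c'$, and $c\,\Pi$ does not depend on $u_i,u_j$. Two integrations by parts now identify the corresponding terms.

There are no boundary contributions. Indeed, if $\partial M$ is a level set of $u_j$, then $a_{Ki}$ vanishes on it, and the difference of the two terms is
$$
\partial_j(c\,\Pi\,a_{Ki}\,\partial_ia'_{Kj})-\partial_i(c\,\Pi\,a_{Ki}\,\partial_ja'_{Kj}).
$$
If it is a level set of $u_i$, we argue in the same way with $a'_{Kj}$. In the other cases both derivatives are tangential.

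Now fix $A'$. After an integration by parts the difference of the two sides of the lemma becomes $\int_M g(A,\beta)+\int_{\partial M}g(A,\beta')$ with smooth forms $\beta,\beta'$. By the above, $\beta$ and the normal part of $\beta'$ vanish on dense sets, hence everywhere. This proves the identity for all $A$ with $\iota^*A=0$.
\end{proof}

\begin{Lemma}\label{bdry}
If $A\in\mathcal H^p_\lambda$, then $\iota^*(T(z,w)A)=0$.
\end{Lemma}

\begin{proof}
By continuity we can work in a chart where $\partial M$ is a level set of $u_l$. All equalities below are on $\partial M$. We have $a_I=0$ for $l\notin I$, together with all tangential derivatives. Then $\delta A=0$ gives $\partial_la_{Kl}=0$ for all $K\not\ni l$ with $|K|=p-1$.

Let $|I|=p$ and $l\notin I$. For $j\notin Il$ the component $(d_za)_{Ij}$ vanishes along $\partial M$, so
$$
(T(z,w)a)_I=-\varepsilon_l\,G(z)\prod_{k\in I^c\setminus l}\frac{w-x_k}{x_l-x_k},\qquad G(z)=\partial_l(d_za)_{Il}.
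$$
The top coefficient on the left is $\lambda a_I=0$, so $\deg G<p$. For each $k\in I$ we have $G(x_k)=\partial_k\partial_la_{(I\setminus k)l}=0$. Hence $G\equiv0$.
\end{proof}

{\it Proof of} (iii). By (i) the operators $T(z,w)$ commute with their top coefficient $\delta d$. Together with Lemma \ref{bdry} this shows that they preserve $\mathcal H^p_\lambda$. For $A,A'\in\mathcal H^p_\lambda$ we have $\langle T(z,w)A,A'\rangle=\langle\bar\Lambda_wd_zA,dA'\rangle$, which is symmetric in $A,A'$ by Lemma \ref{green}. Commuting symmetric operators on a finite-dimensional space have a joint orthogonal eigenbasis with real eigenvalues. Theorem \ref{main} is proved.

\section{Case I: spectrum of ellipsoids and electromagnetic resonances}

We treat two manifolds at once: the solid ellipsoid and the closed ellipsoid
$$
\Big\{\sum_{k=1}^{n}\frac{y_k^2}{\alpha_k}\le1\Big\}\subset\mathbb R^n,\qquad
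\Big\{\sum_{k=1}^{n+1}\frac{y_k^2}{\alpha_k}=1\Big\}\subset\mathbb R^{n+1},
$$
with $\alpha_1>\alpha_2>\dots>0$. For the solid one we set $\alpha_{n+1}=0$.

Let $L=\diag(\alpha_k)-y\otimes y$. In the closed case its kernel is the normal line, and we restrict it to the tangent space. The eigenvalues $x_i\in[\alpha_{i+1},\alpha_i]$, $i=1,\dots,n$, are the Jacobi elliptic coordinates. The metric has the form (\ref{LC}) with $du_i^2=\varepsilon_i\,dx_i^2/f(x_i)$, where
$$
f(x)=-4\prod_{k=1}^n(x-\alpha_k)\qquad\text{or}\qquad f(x)=-\frac4x\prod_{k=1}^{n+1}(x-\alpha_k)
$$
respectively. Eliminating $\chi_i$ from (\ref{sys}), we obtain the same equation on all $n$ intervals:
\begin{equation}\label{ode}
f\phi''+\Big(\frac{f'}2-f\,\frac{R'}R\Big)\phi'+RS\,\phi=0 .
\end{equation}
Its singularities at the roots of $R$ are removed by passing back to (\ref{sys}).

The open positive orthant is a single Levi-Civita chart. Its walls $x_i=\alpha_k$, $k\in\{i,i+1\}$, lie in the hyperplanes $y_k=0$, except for the boundary $x_n=0$ of the solid ellipsoid. Near a point of such a wall where all $x_j$ are distinct, $u_i$ is a smooth coordinate, and the reflection $y_k\to-y_k$ acts as $u_i\to-u_i$ (with $u_i$ measured from the wall). So the charts cover everything except the set $\Sigma$ where $x_i=x_{i+1}=\alpha_{i+1}$ for some $i<n$. This is a union of focal quadrics and has codimension 2. For the closed ellipsoid with $n=2$ it consists of four points, and we have the branched covering of the sphere by a torus used in \cite{VY}.

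Choose signs $s_1,\dots,s_{n+1}$, with $s_{n+1}=-1$ in the solid case. At both ends of each interval impose the conditions
\begin{equation}\label{bc}
\chi_i=0\ \text{ at }x_i=\alpha_k\ \text{ if }s_k=1,\qquad \phi_i=0\ \text{ at }x_i=\alpha_k\ \text{ if }s_k=-1 .
\end{equation}

Let us show that $\mathcal H^p_\lambda$, $\lambda>0$, is spanned by single products satisfying (\ref{bc}). The reflections preserve $g$ and $L$, so the joint eigenforms in Theorem \ref{main} can be chosen with a definite parity $s_k$ in each $y_k$. All the forms (\ref{Am}) then have the same parities. On a wall $x_i=\alpha_k$ in the hyperplane $y_k=0$, all $a_I$ with $i\in I$ vanish if $s_k=1$, and all $a_I$ with $i\notin I$ vanish if $s_k=-1$. This means that the $i$-th factor of the tensor (\ref{tensor}) lies in the line of $W_i$ defined by (\ref{bc}).

The walls $x_i=\alpha_i$ already force this tensor to be a single product, and the opposite walls give the remaining conditions. Note that none of $\phi_i,\chi_i$ vanishes identically, because $R,S\ne0$ and $x_i$ is not constant. Hence in the solid case the condition $\iota^*A=0$ gives $\phi_n=0$ at $x_n=0$.

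Conversely, suppose that the $n$ problems (\ref{sys}), (\ref{bc}) have non-zero solutions. Extend $A_p$ and $A_{p+1}$ from the orthant by reflections, with the parities $s_k$. Since $x_i$ is even in $u_i$ about a wall, one of $\phi_i,\chi_i$ is even and the other is odd there. So the extended forms are smooth outside $\Sigma$.

We claim that they are bounded. The only small factors in the denominators of (\ref{norm}) are $x_i-x_{i+1}$, where exactly one of $i,i+1$ belongs to $I$. The numerator then contains $|\chi_i\phi_{i+1}|^2$ or $|\phi_i\chi_{i+1}|^2$. The same sign $s_{i+1}$ governs both intervals at their common end $\alpha_{i+1}$, so one of the two functions vanishes there. Its square is $O(|x-\alpha_{i+1}|)=O(x_i-x_{i+1})$. A single coordinate cannot be close to both ends of its interval, so the claim follows.

The characteristic function of the complement of $\Sigma$ can be approximated by cut-off functions vanishing near $\Sigma$, whose gradients tend to zero in $L^1$. Therefore the first order equations (\ref{max}) hold across $\Sigma$ in the sense of distributions, and $A_p$ is smooth by elliptic regularity. In the solid case we first continue $(\phi_n,\chi_n)$ beyond $x_n=0$, so that only interior regularity is needed.

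Each triple $(s,R,S)$ gives at most one form up to a factor. Different triples give orthogonal forms, because they differ in an eigenvalue of a reflection or of a symmetric operator $T(z,w)$. This establishes the following result.

\begin{Theorem}\label{ell}
Let $M$ be a solid or closed ellipsoid with distinct axes, $0\le p\le n-1$ and $\lambda>0$. Consider all signs $s_k$ and all real polynomials {\rm(\ref{RS})} for which the $n$ boundary value problems {\rm(\ref{sys}), (\ref{bc})} have non-zero solutions. The corresponding separated forms extend to smooth forms on $M$ and make up an orthogonal basis of $\mathcal H^p_\lambda$.
\end{Theorem}

For the solid ellipsoid with $n=3$, $p=1$ and $\lambda=\kappa^2$, the space $\mathcal H^1_\lambda$ consists of the electric fields of the modes of a perfectly conducting cavity with wave number $\kappa$. Here
$$
R=z-\nu,\qquad S=\kappa^2(w-\nu'),
$$
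so (\ref{ode}) becomes (\ref{ode3}), and $A_1$ is the field (\ref{field}). Thus {\it all resonances of the triaxial cavity, with their multiplicities, are given by eight three-parameter eigenvalue problems for $(\kappa,\nu,\nu')$}, one for each choice of $s_1,s_2,s_3$.

\begin{remark}
In the limit of a ball of radius $\sqrt\alpha$ put $x_3=\alpha-r^2$. If $\nu=\alpha$ and $\nu'=\alpha-\ell(\ell+1)/\kappa^2$, then $\phi_3$ satisfies the Riccati--Bessel equation, and $\phi_3=0$ is the classical condition for TE modes. Interchanging $\nu$ and $\nu'$ gives the TM modes.
\end{remark}

\section{Case II: scattering and Dirac monopole in harmonic field}

Now fix $\kappa>0$ and consider the exterior of a perfectly conducting ellipsoid in $\mathbb R^3$. To a tangent vector field $v$ on the unit sphere there corresponds the incident wave
$$
\mathcal Iv(y)=\int_{S^2}e^{i\kappa\,\omega\cdot y}\,v(\omega)\,d\omega .
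$$
We recall the following standard facts \cite{CK}. The map $\mathcal I$ is injective. There is a unique scattered field which satisfies the Silver--M\"uller radiation condition and cancels the tangential part of $\mathcal Iv$ on the ellipsoid. The outgoing part of $\mathcal Iv$ at infinity is $2\pi(i\kappa|y|)^{-1}e^{i\kappa|y|}\,v(y/|y|)$. For the total field $v$ is replaced here by $\mathcal Sv$, where the {\it scattering matrix} $\mathcal S$ is a unitary operator on square integrable tangent fields.

Let us transfer our operators to the sphere. On vector fields in $\mathbb R^3$
$$
T(z,w)=\curl\,(w-L)\,\curl\,(z-L).
$$
Write $\hat\alpha=\diag(\alpha_k)$ and $Jv=\omega\times v$, so that $\curl\mathcal Iv=i\kappa\,\mathcal I(Jv)$. Integration by parts on the sphere gives
$$
y\cdot\mathcal Iv=-\frac1{i\kappa}\int e^{i\kappa\omega\cdot y}\dv v\,d\omega,\qquad
\curl\Big(y\int e^{i\kappa\omega\cdot y}\psi\,d\omega\Big)=-\mathcal I(J\nabla\psi)
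$$
for any function $\psi(\omega)$. Hence $\curl(L\,\mathcal Iv)=i\kappa\,\mathcal I(JNv)$, where
$$
Nv=(\hat\alpha v)^{\rm tan}+\kappa^{-2}\nabla\dv v .
$$
With $N'=J^{-1}NJ$ we obtain
$$
T(z,w)\,\mathcal Iv=\kappa^2\,\mathcal I\big((w-N')(z-N)v\big).
$$
The operators $N,N'$ are symmetric, and they commute by Theorem \ref{main}(i). Moreover
\begin{equation}\label{clebsch}
\kappa^2(\tr\hat\alpha-N-N')=\Delta_{S^2}+\kappa^2(\alpha_1\omega_1^2+\alpha_2\omega_2^2+\alpha_3\omega_3^2),
\end{equation}
where $\Delta_{S^2}=\nabla^*\nabla+1$ is the Hodge Laplacian on 1-forms. The tangent bundle of the sphere is a Hermitian line bundle of curvature $1$. So (\ref{clebsch}) is, up to a constant, the Dirac monopole with $B=1$ in a harmonic field, that is, the quantum Clebsch system of Case I in \cite{VY}.

The operator (\ref{clebsch}) is elliptic. Therefore there is an orthonormal basis of smooth tangent fields $v$ with
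\begin{equation}\label{basis}
Nv=\nu v,\qquad N'v=\nu'v,
\end{equation}
each having definite parities under the three reflections. For such $v$ the field $\mathcal Iv$ is a co-closed joint eigenform with $R=z-\nu$, $S=\kappa^2(w-\nu')$. By Theorem \ref{main}(ii) and the parity argument of Section 4 it is a single product (\ref{prod}). Its factors satisfy (\ref{bc}) at $\alpha_1,\alpha_2,\alpha_3$, and the third one is now defined for all $x_3\le\alpha_3$.

Outside the ellipsoid put $x_3=-\rho^2$, so that $\rho=|y|+O(|y|^{-1})$, and let $u_3$ increase outwards. Then $du_3=\rho^{-2}(1+O(\rho^{-2}))\,d\rho$, and the third system (\ref{sys}) becomes
$$
\frac{d\phi}{d\rho}=-(1+O(\rho^{-2}))\chi,\qquad \frac{d\chi}{d\rho}=\kappa^2(1+O(\rho^{-2}))\phi .
$$
The error terms are integrable. So every non-zero real solution can be normalised by
$$
\phi=\sin(\kappa\rho+\theta)+o(1),\qquad \chi=-\kappa\cos(\kappa\rho+\theta)+o(1),
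$$
with a phase $\theta$ defined modulo $\pi$. Let $(\phi^0,\chi^0)$, with phase $\theta_0$, be the solution satisfying (\ref{bc}) at $x_3=\alpha_3$. We take it as the third factor of $\mathcal Iv$. Let $(\phi^1,\chi^1)$, with phase $\theta_1$, be the solution with $\phi^1=0$ at $x_3=0$.

Replace the third factor of $\mathcal Iv$ by $e^{i(\theta_1-\theta_0)}(\phi^1,\chi^1)$. By Section 4 the new field is a smooth solution of Maxwell equations outside the ellipsoid, and it satisfies the boundary condition. It differs from $\mathcal Iv$ by a product $\mathbf E^s$ whose third factor satisfies
$$
\phi=\big(e^{2i(\theta_1-\theta_0)}-1\big)\frac{e^{i(\kappa\rho+\theta_0)}}{2i}+o(1),\qquad \chi+i\kappa\phi=o(1).
$$

It remains to check the radiation condition. Let $e_1,e_2,e_3$ be the orthonormal coordinate frame, so that $e_3=y/|y|+O(\rho^{-2})$. By (\ref{norm}) the components of $\mathbf E^s$ and $d\mathbf E^s$ in this frame are, uniformly in the direction,
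$$
E^s_j=\frac{b_j\,\phi}{\rho}+O(\rho^{-2}),\qquad (d\mathbf E^s)_{j3}=\frac{b_j\,\chi}{\rho}+O(\rho^{-2}),\qquad E^s_3=O(\rho^{-2}),
$$
where $j=1,2$. The functions
$$
b_1=\frac{\chi_1\phi_2}{\sqrt{x_1-x_2}},\qquad b_2=\frac{\phi_1\chi_2}{\sqrt{x_1-x_2}}
$$
are bounded, as we saw in Section 4. Hence $\iota_{e_3}d\mathbf E^s-i\kappa\mathbf E^s=o(\rho^{-1})$, which is the Silver--M\"uller condition. So $\mathbf E^s$ is the scattered field. Comparing its outgoing part with that of $\mathcal Iv$, we arrive at the following analogue of the Mie solution.

\begin{Theorem}\label{scat}
For every wave number $\kappa>0$ the scattering matrix of a perfectly conducting triaxial ellipsoid is diagonal in the basis {\rm(\ref{basis})}, which is an eigenbasis of the Dirac monopole in harmonic field {\rm(\ref{clebsch})}. Its eigenvalues are
$$
e^{2i(\theta_1-\theta_0)},
$$
where $\theta_0$ and $\theta_1$ are the phases at infinity of the solutions of {\rm(\ref{ode3})} satisfying {\rm(\ref{bc})} at $x=\alpha_3$ and vanishing at $x=0$ respectively. For each basis element the incident, scattered and total fields all have the form {\rm(\ref{field})}.
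\end{Theorem}

\section{Concluding remarks}

Theorem \ref{ell} reduces the spectral problem to ordinary differential equations, but does not label their solutions. In the scalar case this is done by the Klein oscillation theorem. It would be useful to have its analogue for the first order systems (\ref{sys}), whose coefficients change sign.

Our results do not cover the dielectric ellipsoid. The operator (\ref{clebsch}) depends on the wave number, so the interior and exterior problems have different angular bases, just as for scalar waves.

Finally, we assumed that the eigenvalues of $L$ are simple on a dense set. The operators $T(z,w)$ are defined without this assumption, and one can ask whether they commute for an arbitrary pair of geodesically equivalent metrics.

\end{document}
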